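\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}
\numberwithin{equation}{section}
\newcommand{\an}{{\rm an}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Kos}{{\rm Kos}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\Pic}{{\mathcal Pic}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
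\newcommand{\sW}{{\mathcal W}}
\newcommand{\bO}{\bar{\mathcal O}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title{The Universal Property of Deligne Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a multiplicative cohomology theory on complex manifolds which is
given by complexes of sheaves, has additive first Chern classes and
satisfies the projective bundle formula. We prove that it receives a unique
morphism from integral Deligne cohomology. No topology on the cohomology
groups is assumed. It follows that, up to torsion, such a theory separates
no more algebraic cycles than Deligne cohomology does. In particular it kills
the whole Albanese kernel of every smooth projective variety. Esnault and
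Levine \cite{EL}, answering a question of Bloch, had found a curve of
zero-cycles on a product of elliptic curves which analytic motivic
cohomology misses. In the Zariski topology our axioms are satisfied by motivic
cohomology, which detects every cycle.
\end{abstract}

\maketitle

\section{Oriented theories and line bundles}

A \emph{sheaf} is a sheaf of abelian groups on the site of all complex
manifolds, with open covers. Exactness is tested on the stalks at the
origins of the spaces $\C^d$. We write $\bD$ for the unbounded derived category
of sheaves and $\otimes$ for the derived tensor product over $\Z$; on
sheaves of $\Q$-vector spaces this is the ordinary tensor product over $\Q$. If
$\Z[U]$ is the free sheaf on a manifold $U$, then
$\Hom_\bD(\Z[U],F[a])=\H^a(U,F)$, and the $\Z[U]$ generate $\bD$.

Leaving out the powers of $2\pi\sqrt{-1}$, the Deligne complex is
\[
\Z_\sD(n)=[\Z\to\sO\to\Omega^1\to\dots\to\Omega^{n-1}],
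\]
with $\Z$ in degree zero, and $\Z_\sD(n)=\Z$ for $n\le0$. Let
$\pr:\Z_\sD(n+1)\to\Z_\sD(n)$ be the projection. We put
\[
\T=\Z_\sD(1)\cong\sO^*[-1],\qquad \bO=\sO/\Q\cong\sO^*\otimes\Q .
\]

\begin{Def}\label{Oriented}
An \emph{oriented theory} consists of objects $E(n)$ of $\bD$, $n\in\Z$,
and morphisms
\[
1:\Z\to E(0),\qquad E(m)\otimes E(n)\to E(m+n),\qquad c:\T\to E(1)
\]
in $\bD$, subject to two conditions.
\begin{enumerate}
\item The product is associative, commutative and unital in $\bD$.
\item For a line bundle $L$ on $U$, let $c_1(L)\in\H^2(U,E(1))$ be the
image of its class under $c$, and let $\xi=c_1(\sO(1))$. Then for all $U$,
$N$, $a$, $n$, the powers of $\xi$ give an isomorphism
\[
\bigoplus_{i=0}^N\H^{a-2i}(U,E(n-i))\xrightarrow{\ \sim\ }\H^a(U\times\P^N,E(n)).
\]
\end{enumerate}
A \emph{morphism} of oriented theories is a family of morphisms in $\bD$
which respects $1$, the products and $c$.
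\end{Def}

Betti cohomology, with $E(n)=\Z$, is an oriented theory. So are the de Rham
complex $\Omega^\bullet$ and its Hodge filtration $\Omega^{\ge n}$, and so is
their homotopy fiber product $\Z_\sD(n)$. We refer to \cite{EV} for the
product on $\Z_\sD$. Multiplication by $1\in\Z_\sD(-1)$ is $\pr$, and for
$n\ge0$ the product $\Z_\sD(n)\otimes\T\to\Z_\sD(n+1)$ is
\begin{equation}\label{Cup}
x\cup y=\begin{cases}xy&\text{if }\deg x=0,\\
x\wedge dy&\text{if }\deg x>0\text{ and }\deg y=1,\\
0&\text{otherwise.}\end{cases}
\end{equation}
Our aim is Theorem~\ref{Main}: \emph{$\Z_\sD$ is the initial oriented
theory.} The consequences for algebraic cycles are drawn in \S\ref{Cycles}.

We fix an oriented theory $E$ and write
$E^{a,n}(Y)=\Hom_\bD(Y,E(n)[a])$. Since the $\Z[U]$ generate $\bD$,
condition (2) gives
\begin{equation}\label{PBF}
E^{**}(Y\otimes\Z[\P^N])=\bigoplus_{i=0}^NE^{**}(Y)\,\xi^i
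\end{equation}
for every $Y$ in $\bD$. On $\P^N$ one has $\xi^{N+1}=0$, because $\xi$
vanishes on each of the $N+1$ standard charts.

Call $Z\in\bD$ \emph{negligible} if $E^{**}(Y\otimes Z)=0$ for all $Y$, and
call a morphism an \emph{equivalence} if its cone is negligible. The next
lemma will be used without further mention.

\begin{lem}\label{Formal}
Negligible complexes are stable under shifts, cones, direct sums, direct
summands, tensor product with any object of $\bD$, and filtered colimits of
complexes. The direct sum total complex of a complex
$\dots\to Z_1\to Z_0$ of negligible complexes is negligible. If $R$ is a
sheaf of commutative $\Q$-algebras, $Z$ and $F$ are complexes of
$R$-modules and $Z$ is negligible, then so is $Z\otimes^L_RF$.
\end{lem}

\begin{proof}
The first five properties are immediate. The total complex is the union of a
sequence of iterated cones, so the telescope triangle shows that it is
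negligible. Apply this to the standard resolution of a filtered colimit by
direct sums of its terms, and to the bar complex with terms
$Z\otimes R^{\otimes p}\otimes F$.
\end{proof}

The computation of the cohomology of the stack of line bundles in the
following proof is adapted from Annala and Iwasa \cite{AI}.

\begin{prop}\label{Cancel}
For every $Y$ in $\bD$, multiplication by $c$ is an isomorphism
$E^{a,n}(Y)\to E^{a,n+1}(Y\otimes\T)$. The sheaf $\Sym^2_\Q\bO$ is
negligible.
\end{prop}

\begin{proof}
Let $\Pic$ be the stack of line bundles, presented by the simplicial
manifold $(\C^*)^\bullet$, and let $\sL$ be the universal bundle. For a
stack, $\Z[-]$ denotes the complex of chains on the nerve. Let
$\P^\infty=\bigcup\P^N$, and let $i:\P^\infty\to\Pic$ classify $\sO(1)$. By
\eqref{PBF}, $E^{**}(Y\otimes\Z[\P^\infty])$ is the group of homogeneous
power series in $\xi$ with coefficients in $E^{**}(Y)$.

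We first check that $i^*$ is injective on $E^{**}(Y\otimes\Z[\Pic])$.
Form the bundle of lines $\sW=\bigcup_N\P(\sL^{-1}\oplus\sO^N)$ over
$\Pic$, and let $j:\Pic\times\P^\infty\to\sW$ be the hyperplane defined by the
second summand. Over each term $U$ of the simplicial presentation, $\sL$ is trivial
and $j$ is the union of the linear embeddings
$U\times\P^{N-1}\to U\times\P^N$. This is an equivalence by the description
with power series, and hence $j$ is one. The map $t:\sW\to\Pic$ classifying
$\sO(1)$ has the section $\P(\sL^{-1})$, so $j^*t^*$ is injective. As $tj$
factors through $i$, so is $i^*$.

Suppose that $Y\cong Y\otimes\Q$. The rational homology of an abelian group
$A$ is $\bigwedge^*(A\otimes\Q)$. Therefore
$[u_1|\dots|u_k]\mapsto u_1\wedge\dots\wedge u_k$ is a quasi-isomorphism
\[
\Q[\Pic]\to\bigoplus_{k\ge0}(\textstyle\bigwedge^k\bO)[k].
\]
The $k$th summand is the symmetric part of
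$(\T[2]\otimes\Q)^{\otimes k}$, and up to sign the map to it is the $k$th
cup power of the class of $\sL$. Multiplying by $c^k$ on the $k$th factor,
we obtain maps
\begin{multline*}
\prod_kE^{a-2k,n-k}(Y)\to
\prod_kE^{a,n}\big(Y\otimes(\textstyle\bigwedge^k\bO)[k]\big)\\
=E^{a,n}(Y\otimes\Z[\Pic])\xrightarrow{i^*}E^{a,n}(Y\otimes\Z[\P^\infty]).
\end{multline*}
On $\P^N$ only the summands with $k\le2N$ contribute, so the composition
sends $(y_k)$ to $\sum\pm y_k\xi^k$ and is bijective. Since $i^*$ is
injective, the first map is bijective, factor by factor. The factor $k=1$
gives the first assertion for $Y$. Applying it twice, we find that every
class in $E^{**}(Y\otimes\T\otimes\T)$ is a multiple of $c^2$, and so is
invariant under the exchange of the two factors $\T$. The anti-invariant
part of $\T\otimes\T\otimes\Q$ is $(\Sym^2\bO)[-2]$, which proves the second
assertion.

By the triangle $Y\to Y\otimes\Q\to Y\otimes\Q/\Z$, it remains to treat the
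case $Y\otimes\Q=0$. Then $Y\otimes\sO=0$, so $\pr$ identifies
$Y\otimes\T$ with $Y$, and multiplication by $c$ becomes an
$E^{**}(\Z)$-linear map $\tau:E^{a,n}(Y)\to E^{a,n+1}(Y)$. The image in
$\H^2(\P^1,E(0))$ of the topological Chern class of $\sO(1)$ vanishes at a
point, so it is $s\xi$ for some $s\in E^{0,-1}(\Z)$. Pulling back along the
map $\Z[\P^1]\to\T[2]$ given by $\sO(1)$, we get $y\xi=\tau(y)s\xi$. Thus
$y=s\tau(y)=\tau(sy)$, and $\tau$ is bijective.
\end{proof}

\section{The projective line and the Cauchy kernel}

An oriented theory need not be invariant under homotopies parametrized by a
disk or by $\C$. As in \cite{AHI}, we use $\P^1$ instead.

\begin{lem}\label{Homotopy}
Let $Q_1\to Q_2\to\cdots$ be maps of sheaves. Suppose that for each $i$ there
is a map $Q_i\otimes\Z[\P^1]\to Q_{i+1}$ which is zero at $0$ and is the
given map at $\infty$. Then $\varinjlim Q_i$ is negligible.
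\end{lem}

\begin{proof}
By \eqref{PBF}, the restrictions to $0$ and to $\infty$ agree on
$E^{**}(Y\otimes Q_i\otimes\Z[\P^1])$. So the inverse system
$E^{**}(Y\otimes Q_i)$ has zero transition maps, and its $\varprojlim$ and
$\varprojlim^1$ vanish.
\end{proof}

Let $\Delta_r\subset\C$ be the open disk of radius $r$, and
$\Delta=\Delta_1$. For an open polydisk $V$, define $\sO$-modules by
\[
\sO^V(U)=\sO(U\times V),\qquad
\sO^{\bar\Delta^k\times V}=\varinjlim_{r>1}\sO^{\Delta_r^k\times V}.
\]

\begin{lem}\label{Flat}
These $\sO$-modules are flat, and the multiplication
$\sO^{\Delta_r}\otimes_\sO\sO^V\to\sO^{\Delta_r\times V}$ is injective.
\end{lem}

\begin{proof}
A three-term exact sequence of finite free $\sO_{U,x}$-modules extends to an
exact sequence of sheaves near $x$. It stays exact after pull-back along the
flat projection from $U\times V$. By Cartan's Theorem B it stays exact on
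sections over $U'\times V$, for every small Stein neighborhood $U'$ of $x$.
This proves flatness.

In particular the stalk of the tensor product is torsion free. After
multiplication by a non-zero germ, an element of the kernel has the form
$\sum_{j=1}^ms_j\otimes g_j$ with the $s_j$ linearly independent over
$\sO_{U,x}$. The matrix of Taylor coefficients of the $s_j$ in the variable
of $\Delta_r$ then has a non-zero $m\times m$ minor. This minor kills each
$g_j$, so $g_j=0$.
\end{proof}

\begin{prop}\label{Cauchy}
The multiplication
$\sO^{\bar\Delta^k}\otimes_\sO\sO^V\to\sO^{\bar\Delta^k\times V}$ is an
equivalence.
\end{prop}

\begin{proof}
Take $k=1$, and let $Q_r$ be the cokernel of the injection in
Lemma~\ref{Flat}. Let $r'>r$, and let $f(u,z,v)$ be holomorphic on
$U\times\Delta_{r'}\times V$. With $w$ the coordinate on $\P^1$, the functions
\[
\frac{w}{w-z}\,f(u,z,v)\quad\text{and}\quad
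\frac{w}{w-z}\,\big(f(u,z,v)-f(u,w,v)\big)
\]
are sections of $\sO^{\Delta_r\times V}$ over $U\times\{r<|w|\le\infty\}$
and over $U\times\{|w|<r'\}$, respectively. On the overlap they differ by
the product of the section $w/(w-z)$ of $\sO^{\Delta_r}$ and the section
$f(u,w,v)$ of $\sO^V$. They therefore glue to an element of
$Q_r(U\times\P^1)$, which is additive in $f$ and natural in $U$. If
$f=s(u,z)g(u,v)$, then both functions are products of the same kind, and the
element is zero.

We have thus defined a map $Q_{r'}\otimes\Z[\P^1]\to Q_r$. It is zero at $w=0$
and is the restriction at $w=\infty$. Lemma~\ref{Homotopy}, for a sequence of
radii decreasing to $1$, settles the case $k=1$.

Passing to a colimit, we may replace $V$ in this case by
$\bar\Delta^l\times V$. By induction,
$(\sO^{\bar\Delta})^{\otimes_\sO k}\otimes_\sO\sO^V\to\sO^{\bar\Delta^k\times V}$
is an equivalence. Taking for $V$ a point, so is
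$(\sO^{\bar\Delta})^{\otimes_\sO k}\to\sO^{\bar\Delta^k}$. All these modules
are flat, and the proposition follows.
\end{proof}

\section{Infinite sums}

Let $R=\sO\otimes\sO$ be the algebraic tensor product over $\Q$, and let
$\hat R(U)$ be the ring of germs of holomorphic functions along the diagonal
of $U\times U$. A section of $\hat R$ is locally an infinite sum
$\sum f_n(x)g_n(y)$. In this section we turn that observation into a flat
resolution of $\hat R$ over $R$. The theory $E$ plays no part.

For $n\in\Z^k$ put $|n|=\sum|n_j|$. We use two sheaves of families
$(f_n)_{n\in\Z^k}$ of holomorphic functions. A family belongs to $\sS_k$ if
each point has a neighborhood on which $\sup|f_n|=O(e^{-\epsilon|n|})$ for
some $\epsilon>0$. It belongs to $\sG_k$ if each point has a neighborhood
on which $\sup|f_n|=O(e^{\delta|n|})$ for every $\delta>0$. Cutting $\Z^k$
into $2^k$ copies of $\N^k$ and forming generating series, we get
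\begin{equation}\label{Series}
\sS_k\cong(\sO^{\bar\Delta^k})^{\oplus2^k},\qquad
\sG_k\cong(\sO^{\Delta^k})^{\oplus2^k}.
\end{equation}

Both sheaves are modules over the ring $C_k$ of functions
$\Z^k\to\Q(\sqrt{-1})$ with finitely many values. This ring is a filtered union
of finite \'etale $\Q$-algebras. Hence every $C_k$-module is flat, and for a
module $M$ over $C_k\otimes C_k$ the quotient
\[
M_\natural=M\otimes_{C_k\otimes C_k}C_k
\]
is, functorially in $M$, a filtered colimit of direct summands of $M$. In
particular $\sS_k\otimes_{C_k}\sG_k=(\sS_k\otimes\sG_k)_\natural$ is flat
over $R$.

A \emph{tower} $P$ is a sequence $(P_k)_{k\ge0}$ of groups or sheaves, with
commuting automorphisms $t_1,\dots,t_k$ of $P_k$ and maps
$\iota:P_k\to P_{k+1}$ which commute with $t_1,\dots,t_k$. Let $\Kos_k(P)$ be
the Koszul complex of $1-t_1,\dots,1-t_k$ on $P_k$, placed in homological
degrees $0,\dots,k$, and set
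\[
\Kos(P)=\varinjlim_k\Kos_k(P).
\]
This is an exact functor of $P$. The $\sS_k$ and the $\sG_k$ form towers:
$t_j$ replaces the index $n_j$ by $n_j-1$, and $\iota$ is extension by zero from
$\Z^k\times\{0\}$. Acting on both factors at once, we get a tower
$\sS\otimes_C\sG$.

Summation over the last index gives an exact sequence
\[
0\to\sS_k\xrightarrow{1-t_k}\sS_k\to\sS_{k-1}\to0,
\]
because the partial sums of an exponentially decreasing family with sum zero
decrease exponentially in both directions. Thus summation is a
quasi-isomorphism
\begin{equation}\label{Sum}
\Kos(\sS)\xrightarrow{\ \sim\ }\sO.
\end{equation}

\begin{lem}\label{Swindle}
Let $P$ be a tower. Suppose that for some $d$ and every $k$ there are maps
$h_1,\dots,h_d:P_k\to P_{k+d}$, commuting with $t_1,\dots,t_k$, such that
$\iota^d=\sum_j(1-t_{k+j})h_j$. Then $\Kos(P)$ is acyclic.
\end{lem}

\begin{proof}
Each $h_j$ induces a chain map $\Kos_k(P)\to\Kos_{k+d}(P)$, and $1-t_{k+j}$
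acts as zero on the homology of the target.
\end{proof}

\begin{prop}\label{Resolution}
The map $\Sigma(f\otimes g)=\sum_nf_n(x)g_n(y)$ is a quasi-isomorphism of
complexes of $R$-modules
\[
\Sigma:\Kos(\sS\otimes_C\sG)\to\hat R.
\]
\end{prop}

\begin{proof}
Let $S_k$ and $G_k$ be the stalks of $\sS_k$ and $\sG_k$ at $0\in\C^d$, and
let $\hat S_k$ be the stalk of $\sS_k$ at $0\in\C^d\times\C^d$. By the
identity theorem, an element of one of these stalks is determined by the
germs of its members. Let $P_k\subset\hat S_k$ be the subgroup generated by
the families $(f_n(x)g_n(y))_n$ with $f\in S_k$ and $g\in G_k$. The stalk of
$\Sigma$ is the composition
\[
\Kos(S\otimes_CG)\to\Kos(P)\to\Kos(\hat S)\to\C\{x,y\}.
\]
The last map is a quasi-isomorphism by \eqref{Sum}. We treat the other two
in turn.

\emph{The first map.} Let $L_k$ be the ring of bounded functions
$\Z^k\to\C$. We claim that $S_k$ is flat over $L_k$ and that
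$S_k\otimes_{L_k}G_k=P_k$. Given a row $f=(f^1,\dots,f^l)$ of elements of
$S_k$, let $q_n$ be the orthogonal projection of $\C^l$ onto the space of
linear relations among $f^1_n,\dots,f^l_n$. Then $q=(q_n)$ is a matrix over
$L_k$, and $fq=0$. Any column $b$ over $L_k$ with $fb=0$ satisfies $b=qb$,
which verifies the equational criterion for flatness. Likewise, if $g$ is a column
over $G_k$ with $f_n(x)g_n(y)=0$ for all $n$, then $g=qg$, so that
$f\otimes g=fq\otimes g=0$. This proves the claim.

Put $\bar L_k=L_k/C_k$. As all $C_k$-modules are flat, the normalized bar
complex with terms
\[
N^p_k=S_k\otimes_{C_k}\bar L_k^{\otimes_{C_k}p}\otimes_{C_k}G_k,\qquad p\ge0,
\]
computes ${\rm Tor}^{L_k}_*(S_k,G_k)$. So $\dots\to N^1\to N^0\to P\to0$ is an
exact sequence of towers, and it is enough to show that $\Kos(N^p)$ is
acyclic for $p\ge1$.

Let $\Lambda_k$ be the ring of bounded functions $\Z^k\to\Z[\sqrt{-1}]$, so
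that $C_k=\Lambda_k\otimes\Q$. The torus $\C/\Z[\sqrt{-1}]$ is compact, so
$L_k/\Lambda_k$ is the group of \emph{all} functions from $\Z^k$ to this
torus. For such a function $\theta$, and for $f\in S_k$, define families on
$\Z^{k+1}$ by
\[
\theta'_{n,m}=2^m\theta_n,\qquad f'_{n,m}=2^{-m}f_n\qquad(m\ge0),
\]
and by zero for $m<0$. Then $f'\in S_{k+1}$. The map $\theta\mapsto\theta'$
is $\Lambda_k$-linear, so it induces a $C_k$-linear map
$\bar L_k\to\bar L_{k+1}$. Define $h:N^p_k\to N^p_{k+1}$ by
\[
h(f\otimes\theta\otimes\eta)=f'\otimes\theta'\otimes\eta,
\]
where $\eta$ stands for the remaining factors, each extended to be constant
in $m$. This map commutes with $t_1,\dots,t_k$. Let $\chi\in C_{k+1}$ be
the characteristic function of $\{m\ge1\}$. Then
\[
t_{k+1}f'=2\chi f',\qquad 2\,t_{k+1}\theta'=\chi\theta',\qquad
t_{k+1}\eta=\eta.
\]
Moving the factor $2$ across the tensor sign gives $t_{k+1}h=\chi h$. Hence
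$(1-t_{k+1})h$ is the part of $h$ supported on $m=0$, which is $\iota$. Now
apply Lemma~\ref{Swindle}.

\emph{The second map.} We apply Lemma~\ref{Swindle} to $\hat S/P$. For a germ
$\phi=\sum_{\alpha\in\N^d}\phi_\alpha(y)x^\alpha$, put
$\|\phi\|_r=\sum_\alpha r^{|\alpha|}\sup_{\Delta_r^d}|\phi_\alpha|$. By the
Cauchy estimates, a family $(\phi_n)$ is in $\hat S_k$ if and only if
$\|\phi_n\|_r=O(e^{-\epsilon|n|})$ for some $r,\epsilon>0$.

Define maps $e_0,\dots,e_d$ and $h_1,\dots,h_d$ from $\hat S_k$ to
$\hat S_{k+d}$ as follows. The members of $e_j\phi$ and $h_j\phi$ with index
$(n,a)$ are zero unless $a\in\N^j\times\{0\}^{d-j}$. For such $a$, they are the
sums of the terms $\phi_{n,\alpha}(y)x^\alpha$ with
\begin{align*}
&\alpha_1=a_1,\dots,\alpha_{j-1}=a_{j-1},\ \alpha_j=a_j&&\text{for }e_j,\\
&\alpha_1=a_1,\dots,\alpha_{j-1}=a_{j-1},\ \alpha_j>a_j&&\text{for }h_j.
\end{align*}
Only terms with $|\alpha|\ge|a|$ occur, so the norm $\|\ \|_{r/2}$ of either
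sum is at most $2^{-|a|}\|\phi_n\|_r$. The maps are therefore well defined.
They commute with $t_1,\dots,t_k$, and
\[
e_0=\iota^d,\qquad(1-t_{k+j})h_j=e_{j-1}-e_j.
\]
Since the $h_j$ act only on the variables $x$, they send $P_k$ to $P_{k+d}$.
Finally,
\[
(e_d\phi)_{n,a}=\big(e^{-\epsilon|n|}(x/r)^a\big)\cdot
\big(e^{\epsilon|n|}r^{|a|}\phi_{n,a}(y)\big)\qquad(a\in\N^d).
\]
The first factor is in $S_{k+d}$ and the second is bounded, so $e_d$ takes
values in $P_{k+d}$. Thus $\iota^d=\sum(1-t_{k+j})h_j$ on $\hat S/P$.
\end{proof}

\section{Universality}

We now combine the last two sections to show that $E$ cannot tell $R$
from $\hat R$ along the diagonal.

\begin{prop}\label{Diagonal}
The map $\hat R\otimes^L_R\sO\to\sO$ given by restriction to the diagonal is
an equivalence.
\end{prop}

\begin{proof}
By Proposition~\ref{Resolution}, the complex $K=\Kos(\sS\otimes_C\sG)$ is a
flat resolution of $\hat R$ over $R$. So $\hat R\otimes_R^L\sO$ is represented by
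$K\otimes_R\sO=\Kos((\sS\otimes_\sO\sG)_\natural)$.

Let $\sM_k$ be the sheaf of matrices $(a_{n,m})_{n,m\in\Z^k}$ of holomorphic
functions such that, locally, there is an $\epsilon>0$ with
$\sup|a_{n,m}|=O(e^{-\epsilon|n|+\delta|m|})$ for every $\delta>0$. It is a
sum of $4^k$ copies of $\sO^{\bar\Delta^k\times\Delta^k}$. By \eqref{Series}
and Proposition~\ref{Cauchy}, the map $f\otimes g\mapsto(f_ng_m)$ is an
equivalence $\sS_k\otimes_\sO\sG_k\to\sM_k$. It is linear over
$C_k\otimes C_k$, and it is a map of towers if $t_j$ shifts $n_j$ and $m_j$
together. Hence
\begin{equation}\label{ToM}
K\otimes_R\sO\to\Kos(\sM_\natural)
\end{equation}
is an equivalence.

Let $\sM^j_k$ consist of the matrices supported on the pairs $(n,m)$ which
first differ in the $j$th place; it is zero for $k<j$. The diagonal matrices
form a copy of $\sS_k$. We get a decomposition of towers
\[
\sM_\natural=\sS\oplus\bigoplus_{j\ge1}\sM^j_\natural.
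\]
Define an endomorphism $\nu_j$ of $\sS_k\otimes_{C_k}\sG_k$ by
\[
\nu_j(f\otimes g)=(n_jf_n)_n\otimes g-f\otimes(n_jg_n)_n
\]
for $k\ge j$, and by zero for $k<j$. It is $R$-linear and commutes with $\iota$
and with all the shifts, so it acts on $K$. Since $\Sigma\nu_j=0$ and $\Sigma$
is a quasi-isomorphism, $\nu_j$ is zero in the derived category of
$R$-modules. It therefore induces zero on $K\otimes_R\sO$ in $\bD$.

Under \eqref{ToM}, $\nu_j$ corresponds to multiplication of $a_{n,m}$ by
$n_j-m_j$. This operator must then act as zero on
$E^{**}(Y\otimes\Kos(\sM_\natural))$ for every $Y$. But it preserves the
decomposition and is an automorphism of $\sM^j$. Hence $\Kos(\sM^j_\natural)$
is negligible.

By \eqref{Sum}, the trace $\Kos(\sM_\natural)\to\Kos(\sS)\to\sO$ is thus an
equivalence. Its composition with \eqref{ToM} sends $f\otimes g$ to
$\sum f_ng_n$, and is the map of the statement.
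\end{proof}

\begin{prop}\label{Forms}
For $n\ge0$, the map $\Omega^n\otimes\bO\to\Omega^{n+1}$,
$\omega\otimes g\mapsto\omega\wedge dg$, is an equivalence.
\end{prop}

\begin{proof}
We use the standard facts on Hochschild complexes in \cite[Chapter~1]{Lo}.
Let $B$ be the bar resolution of $\sO$ by the flat $R$-modules
$B_p=\sO^{\otimes(p+2)}$. Let $\hat B_p(U)$ be the ring of germs of
holomorphic functions along the diagonal of $U^{p+2}$. The formulas for the
differential and the contracting homotopy of $B$ make sense on $\hat B$, so
$\hat B$ is a resolution of $\sO$. It is flat over $\hat R$, which acts
through the two outer variables.

Proposition~\ref{Diagonal} says that $\hat R\otimes_RB\to\hat B$ is an
equivalence. Tensoring over $\hat R$ with $\sO$, we obtain an equivalence
\[
H=\sO\otimes_RB\to\hat H=\sO\otimes_{\hat R}\hat B
\]
from the Hochschild complex of $\sO$ over $\Q$ to its analytic counterpart.

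The formula
\[
\pi(f\otimes g_1\otimes\dots\otimes g_p)=\frac1{p!}\,f\,dg_1\wedge\dots\wedge dg_p
\]
involves only finite jets along the diagonal, so it extends to a chain map
$\pi:\hat H\to\bigoplus_p\Omega^p[p]$. This is a quasi-isomorphism, by the
usual proof of the Hochschild--Kostant--Rosenberg theorem. Indeed, on a stalk,
antisymmetrization maps the Koszul resolution on the regular sequence
$x_i-y_i$ to $\hat B$. Hence the $p$th homology of $\hat H$ is free on the
antisymmetrizations of the tensors $1\otimes x_{i_1}\otimes\dots\otimes x_{i_p}$,
$i_1<\dots<i_p$, and $\pi$ sends these to the standard basis of $\Omega^p$.

The normalized complex $\bar H$, with $\bar H_p=\sO\otimes\bO^{\otimes p}$, is a
quasi-isomorphic quotient of $H$. So $\pi:\bar H\to\bigoplus\Omega^p[p]$ is an
equivalence. As $\sO$ is commutative, the alternating tensors form a subcomplex
\[
\bigoplus_p(\sO\otimes\textstyle\bigwedge^p\bO)[p]\subset\bar H
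\]
with zero differential.

This inclusion is an equivalence in each degree. To see this, let $s_1,\dots,s_{p-1}$ be
the simple transpositions. The elements $1+s_i$ generate the kernel of the
sign character as a right ideal of the rational group ring of the symmetric
group. So the projector onto the complement of $\bigwedge^p\bO$ in
$\bO^{\otimes p}$ factors through a sum of copies of
$\Sym^2\bO\otimes\bO^{\otimes(p-2)}$, which is negligible by
Proposition~\ref{Cancel}.

The restriction of $\pi$ to the subcomplex is thus an equivalence. It is the
direct sum of maps $\sO\otimes\bigwedge^p\bO\to\Omega^p$, so each of these is
an equivalence. Hence so is
\[
\sO\otimes\bO^{\otimes p}\to\Omega^p,\qquad
f\otimes g_1\otimes\dots\otimes g_p\mapsto f\,dg_1\wedge\dots\wedge dg_p.
\]
Comparing the cases $p=n$ and $p=n+1$ finishes the proof.
\end{proof}

\begin{thm}\label{Main}
For every oriented theory $E$ there is a unique morphism of oriented theories
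\[
\rho:\Z_\sD\to E.
\]
Moreover, for $n\ge0$ and all $Y$ in $\bD$, multiplication by
$\rho_n:\Z_\sD(n)\to E(n)$ is an isomorphism
$E^{a,m}(Y)\to E^{a,m+n}(Y\otimes\Z_\sD(n))$.
\end{thm}

\begin{proof}
We show by induction on $n\ge0$ that the product
$\Z_\sD(n)\otimes\T\to\Z_\sD(n+1)$ is an equivalence. For $n=0$ it is the
identity. Consider the exact sequence
\[
0\to\Omega^n[-n-1]\to\Z_\sD(n+1)\xrightarrow{\pr}\Z_\sD(n)\to0.
\]
Formula \eqref{Cup} maps its tensor product with $\T$ to the same sequence
for $n+1$. Since $\Omega^n\otimes\T\cong\Omega^n\otimes\bO[-1]$, the map on
the left-hand terms is a shift of the equivalence of
Proposition~\ref{Forms}. This gives the inductive step.

It follows that the iterated product $\mu_n:\T^{\otimes n}\to\Z_\sD(n)$ is an
equivalence. For $n\ge0$ there is therefore exactly one $\rho_n$ with
$\rho_n\mu_n=c^n$, and any morphism of oriented theories satisfies this
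equation. The two maps $\Z_\sD(m)\otimes\Z_\sD(n)\to E(m+n)$ given by
$\rho_m\cdot\rho_n$ and by $\rho_{m+n}$ agree after composition with the
equivalence $\mu_m\otimes\mu_n$, so they are equal. The last assertion of the
theorem follows from Proposition~\ref{Cancel}.

We turn to negative weights. By Proposition~\ref{Cancel} there is a unique
$\sigma\in E^{0,-1}(\Z)$ such that $\sigma\cdot c=1\circ\pr$ as maps
$\T\to E(0)$. We are forced to take $\rho_{-m}=\sigma^m$. The resulting family is
multiplicative if $\sigma\cdot\rho_{n+1}=\rho_n\circ\pr$ for all $n$. This is
clear for $n<0$. For $n\ge0$, both sides become $c^n\circ(\pr\otimes{\rm id})$
after composition with $\mu_{n+1}$.
\end{proof}

\section{Cycles and symbols}\label{Cycles}

Condition (2) of Definition~\ref{Oriented} is local on $U$, so it holds for
the projectivization of any holomorphic vector bundle. Grothendieck's
construction then gives Chern classes with values in $E$. As $\rho$ respects
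products and $c_1$, they are the images of the Chern classes in Deligne
cohomology.

By a \emph{cycle map} in codimension $p\ge1$ we mean a family of homomorphisms
\[
\cl:\CH^p(X)\to\H^{2p}(X_\an,E(p)),
\]
one for each smooth projective variety $X$ over $\C$, which commutes with
pull-back to projective bundles and sends a product of $p$ divisor classes to
the product of their first Chern classes. The cycle map $\cl_\sD$ to Deligne
cohomology is an example \cite[\S7]{EV}, and so is $\rho\circ\cl_\sD$.

\begin{thm}\label{CycleThm}
Let $\cl$ be a cycle map in codimension $p$ with values in an oriented theory.
Then
\[
(p-1)!\,(\cl-\rho\circ\cl_\sD)=0,
\]
and $\cl=\rho\circ\cl_\sD$ on cycles algebraically equivalent to zero. In
particular, if $\dim X=p$, then $\cl$ vanishes on the whole Albanese kernel
of $X$.
\end{thm}

\begin{proof}
For a subvariety $Z\subset X$ of codimension $p$ one has
$c_p(\sO_Z)=(-1)^{p-1}(p-1)!\,[Z]$ \cite[Example 15.3.1]{F}. On a suitable
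tower of projective bundles over $X$, this Chern class becomes an integral
polynomial in divisor classes. There any two cycle maps agree on it, and
pull-back to the tower is injective on the cohomology of $E$. This proves the
first statement. The second follows because the group of classes algebraically
equivalent to zero is divisible. On zero-cycles of degree zero, $\cl_\sD$ is
the Albanese map.
\end{proof}

\begin{cor}\label{Symbols}
Let $E$ be an oriented theory.
\begin{enumerate}
\item For all $u,v\in\C^*$, the symbol $c(u)c(v)$ is zero in
$\H^2({\rm pt},E(2))$.
\item If $E$ has a morphism to $\Z_\sD$, then $\rho$ is a section of it. Thus
Deligne cohomology is a direct summand of $E$, and a cycle map with values in
$E$ has the same kernel as $\cl_\sD$ after tensoring with $\Q$.
\item If $E$ has a morphism to Betti cohomology, then every integral Hodge class
of degree $2p$ on a compact K\"ahler manifold $X$ comes from $\H^{2p}(X,E(p))$.
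\end{enumerate}
\end{cor}

\begin{proof}
The symbol comes from $\H^2({\rm pt},\Z_\sD(2))=0$. In (2) and (3), uniqueness
in Theorem~\ref{Main} shows that the composition with $\rho$ is the identity,
respectively the projection $\Z_\sD(p)\to\Z$. The image of
$\H^{2p}(X,\Z_\sD(p))$ under this projection is the group of integral Hodge
classes.
\end{proof}

\begin{ex}
Bloch \cite{Bl} used the dilogarithm to construct a complex $\sB(2)$ of
analytic sheaves which maps to $\Z_\sD(2)$ and has top cohomology sheaf
$\sK_{2,\an}$. Esnault \cite{E} lifted $\cl_\sD$ to a map
$\CH^2(X)\to\H^4(X_\an,\sB(2))$. For a surface with $p_g>0$ the Albanese kernel
is infinite dimensional \cite{Mu}, and Bloch asked whether the lifted map
might nevertheless be injective. The \'etale complex of Lichtenbaum \cite{Li}
does have this property.

Esnault and Levine \cite[Theorems 2.3 and 3.1]{EL} gave a negative answer. On
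a product of two Tate elliptic curves, the zero-cycle attached to
$u\otimes(1-u)$ is non-torsion for very general $u$, but it dies in every
analytic complex in which the Steinberg relation holds for constants.
Theorem~\ref{CycleThm} determines how far any analytic theory can go once the
projective bundle formula is required of it: on no variety and in no
codimension does it improve, rationally, on Deligne cohomology.

The complex $\sB(2)$ itself has $\H^2({\rm pt},\sB(2))=K_2(\C)\ne0$. By
Corollary~\ref{Symbols}(1) it cannot be made, with its symbols, the weight two
part of an oriented theory. The same holds for the sheaves of Milnor
$K$-groups of holomorphic functions. For these sheaves, H\"ormann \cite{H} has
proved the rational analogue of Corollary~\ref{Symbols}(3) with $p=2$ for
abelian varieties of CM type.
\end{ex}

\begin{rem}
Theorem~\ref{Main} is an analytic counterpart of the theorem of Levine and
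Morel \cite{LM} that, in characteristic zero, the Chow ring is the universal
oriented cohomology theory with additive first Chern class. Using the
projective bundle formula in place of homotopy invariance is the point of view
of \cite{AI} and \cite{AHI}. The idea that Deligne cohomology should play the
role of motivic cohomology for complex manifolds underlies Clausen's
conjecture on the $K$-theory of nuclear sheaves \cite{Cl}, which concerns one
particular theory. Arguments with infinite sums, in the spirit of \S3, are
familiar from the $K$-theory of operator ideals; see \cite{CT}.
\end{rem}

\begin{rem}
The symbol of the two coordinates is non-zero in the Deligne cohomology of
every non-empty open subset of $(\C^*)^2$. So no proof of
Corollary~\ref{Symbols}(1) can depend holomorphically on $u$ and $v$. In our
argument the step which does not is the reduction modulo $\Z[\sqrt{-1}]$ in
Proposition~\ref{Resolution}. The argument also uses the projective bundle
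formula in an essential way, and it does not determine the kernel of
$\CH^2(X)\to\H^4(X_\an,\sB(2))$ itself.
\end{rem}

\end{document}
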